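\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,typearea,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Lie}{Lie}

\title{Rational torsion on abelian varieties and the genus of the base curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a traceless abelian variety of dimension $g$ over the function field $K$ of a curve $B$ in characteristic $0$. We prove that $\#A(K)_{\tor}\le 10^{11g}(g(B)+1)^{g}$. The bound of Gao--Gu and Huang has exponent $16g$.

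If some fiber of the N\'eron model has no abelian part, for instance if $A$ has a place of totally degenerate reduction, we prove that $\#A(K)_{\tor}\le 10^{100g}(g(B)+1)^{2g/3}$. Apart from the number $10^{100}$, this is optimal simultaneously in the dimension and in the genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies how fast the rational torsion of an abelian variety over a function field can grow with the genus of the base. Throughout, $k$ is an algebraically closed field of characteristic $0$, $B/k$ is a smooth projective irreducible curve of genus $g(B)$, and $K=k(B)$. An abelian variety $A/K$ is \emph{traceless} if its $K/k$-trace is zero.

The \emph{Geometric Uniform Boundedness Conjecture} predicts that $\#A(K)_{\tor}$ is bounded in terms of $\dim A$ and $K$ for traceless $A$. It was proved by Levin \cite{Le} for elliptic curves, by Bakker--Tsimerman \cite{BT} in the case of real multiplication, and by Looper--Yap \cite{LY} in general. Gao--Gu \cite[Thm.~1.3]{GG} gave the first explicit bound. If no factor of $A$ has good reduction everywhere, it reads
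\[
\#A(K)_{\tor}\le c_0(g)\,(g(B)+1)^{16g},\qquad g=\dim A,
\]
with $\log c_0(g)$ of order $g^3$. In general they need a further factor which is triply exponential in $g(B)$. That factor was reduced by Gu \cite{Gu}. Then Huang \cite{Hu} proved the bound $c(g)(g(B)+1)^{8g}$ in the case of good reduction everywhere, so that the exponent $16g$ is now known for all traceless $A$.

In the opposite direction, let $E$ be the universal elliptic curve over the modular curve $B=X(n)$, $n\ge3$. Then $E^g$ has $n^{2g}$ rational points of order dividing $n$, while $g(B)\le n^3/24$. So no exponent smaller than $2g/3$ is possible.

\subsection{Main results}
Our first theorem applies to all traceless abelian varieties.

\begin{thm}[General bound]\label{ThmGeneral}
Every traceless abelian variety $A/K$ of dimension $g$ satisfies
\[
\#A(K)_{\tor}\le 10^{11g}\,(g(B)+1)^{g}.
\]
\end{thm}

Our second theorem reaches the exponent $2g/3$ under a condition at a single place. Say that $A$ has \emph{affine reduction} at $v$ if the fiber at $v$ of its N\'eron model is an affine group, that is, has abelian rank $0$. Totally degenerate reduction and potentially totally degenerate reduction are special cases. Such an $A$ is automatically traceless.

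\begin{thm}[Optimal bound]\label{ThmOptimal}
Let $A/K$ be an abelian variety of dimension $g$. Assume that each $K$-simple factor of $A$ has affine reduction at some place. Then
\[
\#A(K)_{\tor}\le 10^{100g}\,(g(B)+1)^{2g/3}.
\]
Moreover, let $t(g,q)$ be the maximum of $\#A(K)_{\tor}$ over all $B$ of genus at most $q$ and all such $A$. Then for all $g\ge1$ and $q\ge 0$,
\[
(q+1)^{2/3}\le t(g,q)^{1/g}\le 10^{100}(q+1)^{2/3}.
\]
\end{thm}

In two classical situations any place of bad reduction suffices.

\begin{cor}\label{CorIntro}
Let $A/K$ have dimension $g$ and at least one place of bad reduction.
\begin{enumerate}
\item[(i)] If $\mathrm{End}_K(A)\otimes\Q$ contains a totally real field of degree $g$, then $\#A(K)_{\tor}\le 10^{100g}(g(B)+1)^{2g/3}$.
\item[(ii)] If $A[n]\subseteq A(K)$, then $n^3\le 10^{150}\,g\,(g(B)+1)$.
\end{enumerate}
\end{cor}

The powers of $g(B)$ are again optimal. For curves meeting the boundary of the moduli space, part (i) gives the sharp dependence on the genus in \cite{BT}. Part (ii) does the same for the bounds on level structures of Nadel \cite{Nad} and Hwang--To \cite{HT}.

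\begin{rmk}
We expect the exponent $2g/3$ to hold for every traceless $A$, but we do not prove this. Proposition~\ref{PropThree}(i) and Lemma~\ref{LemArakelov} give it also for $K$-simple $A$ whose conductor has degree at least $g\cdot g(B)^{2/3}$. For the remaining $A$, the best exponent lies between $2g/3$ and $g$.
\end{rmk}

\subsection{Strategy of the proof}
We follow the Diophantine scheme of Gao--Gu \cite{GG}. Sections of a polarization have small jets at certain places, a zero estimate shows that these jets cannot all vanish, and the Arakelov inequality controls their degrees. We express this as a slope inequality in the sense of Bost \cite{Bo}. Three further ingredients give the exponents and the constants.

First, we glue $A$ along its torsion to a constant copy of one of its good fibers. Over the chosen point, the glued variety contains a diagonal of very small degree, which has the same effect as a bad fiber. Derivatives along the constant factor cost little, and this gives the exponent $g$. The use of a product and its diagonal is borrowed from isogeny estimates \cite{MW}.

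Second, at a place with a toric part we keep only the torsion points lying in a ball of the skeleton. This pigeonhole principle is classical; see \cite{HS,GR} and the archimedean argument of \cite{GG}. We apply it both to $A$ and to the dual of $A/A(K)_{\tor}$. If the reduction is affine, one of the two skeleta has large volume, and this gives the exponent $2g/3$.

Third, the zero estimates of Philippon \cite{Ph} and Nakamaye \cite{Nak} would cost a factor $g^{O(g)}$. We prove weighted versions with absolute constants. Their proof combines a theorem of Kneser type for subvarieties with an averaging over Galois conjugates.

\subsection{Organization of the paper}
The local invariants are introduced in \S\ref{SecPrelim}, and the zero estimates are proved in \S\ref{SecZero}. We set up the slope inequality in \S\ref{SecSlope} and estimate its local terms in \S\ref{SecLocal}. In \S\ref{SecThree} we deduce three bounds for simple abelian varieties. The main results follow in \S\ref{SecProofs}.

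\section{Notation and preliminaries}\label{SecPrelim}

By the Lefschetz principle we assume $k=\C$. Put $q=g(B)$. In this section $A/K$ is any polarized abelian variety of dimension $g$, and $U\subseteq B$ is its locus of good reduction.

\subsection{Lattices}
Let $V$ be the rational first homology of a fiber of $A$ over $U$, with its monodromy action and its polarization $\psi$. By the theorem of the fixed part, $A$ is traceless if and only if $V$ has no non-zero invariant vector. Each monodromy-stable lattice $\Lambda\subseteq V$ defines an abelian variety $A_\Lambda$ which is $K$-isogenous to $A$. Let $\Lambda^\vee$ be the dual lattice for $\psi$, and let $\chi(\Lambda)=|\mathrm{Pf}(\psi|_\Lambda)|$ be the symplectic covolume. Then $\chi(\Lambda^\vee)=\chi(\Lambda)^{-1}$.

A finite subgroup $T\subseteq A_\Lambda(K)$ has the form $\Lambda'/\Lambda$, where $(\gamma-1)\Lambda'\subseteq\Lambda$ for all $\gamma\in\pi_1(U)$. By duality $\Lambda^\vee/\Lambda'^\vee$ is a group of $K$-points of $A_{\Lambda'^\vee}$, of the same order. We have
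\begin{equation}\label{EqChi}
\chi(\Lambda)\chi(\Lambda'^\vee)=\#T,\qquad \chi(\Lambda')\chi(\Lambda^\vee)=(\#T)^{-1}.
\end{equation}

\subsection{Local invariants}
Let $\gamma$ be the local monodromy at $v\in B$. Write $V=V_1\oplus V_{\ne1}$, where $V_1$ is the generalized eigenspace for the eigenvalue $1$ and $V_{\neq1}$ is its orthogonal complement. Put $Y=(\gamma-1)V_1$. Then $Y\subseteq V^\gamma$ and $Y^\perp=V^\gamma\oplus V_{\ne1}$. By \cite[Exp.~IX]{SGA}, the toric, abelian and unipotent ranks of the fiber of the N\'eron model are
\[
r_v=\dim Y,\qquad a_v=\tfrac12\dim (V^\gamma/Y),\qquad u_v=\tfrac12\dim V_{\ne1}.
\]
The conductor exponent is $f_v=r_v+2u_v$. Put $f=\sum_vf_v$.

The logarithm $\mathfrak n$ of the unipotent part of $\gamma$ has square zero, and $Q(x)=|\psi(\mathfrak nx,x)|$ is a positive semi-definite quadratic form with kernel $\ker\mathfrak n$. Its restriction to $V_1$ induces a Euclidean norm on $V/Y^\perp=V_1/V^\gamma$. Denote by $\bar x$ the image of $x\in V$ in this space. Then
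\begin{equation}\label{EqQ}
Q(x)\ge|\bar x|^2 .
\end{equation}
We attach three covolumes to $\Lambda$, each equal to $1$ when the space in question is zero:
\begin{itemize}
\item $\kappa_v(\Lambda)$, that of the image $\bar\Lambda$ of $\Lambda$ in $V/Y^\perp$;
\item $\chi_v(\Lambda)$, that of the image of $\Lambda\cap V^\gamma$ in the symplectic space $V^\gamma/Y$;
\item $c_v(\Lambda)$, that of the image of $\Lambda$ in $V/V^\gamma=(V_1/V^\gamma)\oplus V_{\ne1}$, for the product of the Euclidean and symplectic volumes.
\end{itemize}
The lattices $\Lambda\cap Y$ and $\overline{\Lambda^\vee}$ are dual to each other. Computing $\chi(\Lambda)$ along the filtration $Y\subseteq V^\gamma\subseteq V$ therefore gives
\begin{equation}\label{EqCovol}
c_v(\Lambda)\chi_v(\Lambda)=\chi(\Lambda)\kappa_v(\Lambda^\vee).
\end{equation}

\subsection{Coordinates near a place}\label{SubsecCoord}
Let $t$ be a local parameter at $v$, and let $s$ be a root of $t$ of sufficiently divisible order. Choose a Lagrangian subspace of $V$ containing the image of $\mathfrak n$. Choose a basis $\xi_1,\dots,\xi_g$ of its intersection with $\Lambda$ which starts with a basis of $\Lambda\cap Y$. Complete it to a symplectic basis of $V$, and write vectors of $V$ as $(\ba,\bb)\in\Q^g\times\Q^g$.

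The $\xi_i$ form a frame of the Lie algebra of the semi-stable model over the $s$-disc. In the corresponding coordinates $z\in\C^g$, the vector $(\ba,\bb)$ maps to $\ba+\tau\bb$. By the nilpotent orbit theorem \cite{Sch},
\begin{equation}\label{EqTau}
\tau=\frac{\log t}{2\pi i}\,Q+\tau_0(s).
\end{equation}
Here $Q$ is viewed as a form in $\bb$, the matrix $\tau_0$ is holomorphic at $0$, and $\mathrm{Im}\,\tau_0(0)$ is positive definite on $\ker Q$.

By \cite{Ed}, the Lie algebra of the N\'eron model over $B$ consists of the sections invariant under the Galois group of $s$ over $t$. Elements of $V^\gamma$ are such sections. Choose a frame of eigenvectors for this group which starts with $\xi_1,\dots,\xi_{r_v}$. It gives linear coordinates $(x,y)\in\C^{r_v+a_v}\times\C^{u_v}$, where $x$ corresponds to the invariant vectors of the frame. The \emph{N\'eron coordinates} are $(x,\eta)$, where
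\[
y_j=t^{\beta_j}\eta_j,\qquad \beta_j\in\Q,\quad 0<\beta_j<1 .
\]
At $s=0$, the space $(V^\gamma/Y)_\R$ maps isomorphically onto $\C^{r_v+a_v}/\C^{r_v}$ and is polarized by $\psi$. The limit Hodge filtration shows that the eigenvalues of $\gamma$ on $V_{\ne1}$ are the $\exp(\pm2\pi i\beta_j)$. Put $\Delta_v(\Lambda)=\beta_1\cdots\beta_{u_v}\,c_v(\Lambda)$.

\begin{lemma}\label{LemDual}
If $(\gamma-1)\Lambda'\subseteq\Lambda$, then
\[
c_v(\Lambda')c_v(\Lambda^\vee)\ge4^{-u_v},\qquad \Delta_v(\Lambda')\Delta_v(\Lambda^\vee)\ge(2\pi)^{-2u_v}.
\]
\end{lemma}
\begin{proof}
The form $\psi((\gamma-1)\cdot,\cdot)$ descends to a non-degenerate bilinear form on $V/V^\gamma$, and it takes integer values on $\Lambda'\times\Lambda^\vee$. In bases of the images of these two lattices, its determinant has absolute value
\[
c_v(\Lambda')c_v(\Lambda^\vee)\,\big|\det(\gamma-1\mid V_{\ne1})\big|=c_v(\Lambda')c_v(\Lambda^\vee)\prod_j|1-\exp(2\pi i\beta_j)|^2 .
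\]
This number is at least $1$, and $|1-\exp(2\pi i\beta_j)|\le\min\{2,2\pi\beta_j\}$.
\end{proof}

\subsection{The Arakelov inequality}
Let $\omega_A$ be the dual of the Lie algebra of the N\'eron model. It is a vector bundle of rank $g$ on $B$, and it depends only on the isogeny class of $A$. Its pullback to a semi-stable cover contains the Hodge bundle, which is nef and of the same rank. So $\omega_A$ is nef. Put
\[
\fh=\deg\omega_A+g .
\]
We need the inequality of Faltings \cite{Fa} and Deligne \cite{De} in the following form.

\begin{lemma}\label{LemArakelov}
If $A$ is traceless, then $\fh\le gq+f/2$.
\end{lemma}
\begin{proof}
Let $j\colon U\to B$ be the inclusion. As $V$ is self-dual and has no invariants, $H^1(B,j_*V)$ has dimension $2g(2q-2)+f$. By Zucker \cite{Zu} it carries a pure Hodge structure of weight $0$ whose $(-1,1)$-part is $H^1(B,\omega_A^\vee)$. (In the non-semi-stable case, take invariants from a semi-stable Galois cover.) Hodge symmetry and Riemann--Roch give $2(\deg\omega_A+g(q-1))\le2g(2q-2)+f$.
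\end{proof}

\section{Zero estimates with absolute constants}\label{SecZero}

\subsection{Setting up}
Let $X$ be an abelian variety of dimension $n\ge1$ over a field $F\supseteq\C$. Subvarieties are taken over $\bar F$ unless we say otherwise. A \emph{divisor} is an effective $\Q$-divisor, and an \emph{$F$-divisor} is a Galois-invariant one. We write $D'\preceq D$ if $D-D'$ is nef. A non-ample $F$-divisor is pulled back from the quotient of $X$ by a non-zero abelian subvariety defined over $F$.

Fix an $F$-basis $z_1,\dots,z_n$ of $(\Lie X)^\vee$ and positive rational \emph{weights} $w_1,\dots,w_n$. Through the exponential map, the $z_i$ are formal coordinates at every point $x$. Let $\nu_x(D)$ be the least weight of a monomial in a local equation of $D$ at $x$, extended linearly to $\Q$-divisors. For a set $S$ put $\nu_S(D)=\min_{x\in S}\nu_x(D)$. These numbers depend only on the filtration of $(\Lie X)^\vee$ defined by the weights. Quotients of $X$ inherit such a filtration, and $\nu$ is compatible with pullback. Finally put
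\[
\delta(D)=\big(w_1\cdots w_n\cdot D^n/n!\big)^{1/n}.
\]

\subsection{Four lemmas}
Write $jZ=Z+\dots+Z$, with $j$ terms. The first lemma is an analogue of Kneser's theorem. It is proved by the tangency argument of Debarre \cite{Deb}.

\begin{lemma}\label{LemKneser}
Let $Z\subseteq X$ be irreducible of dimension $d$. Then $jZ$ contains a translate of an abelian subvariety $H$ with $j(d-\dim H)\le n-\dim H$.
\end{lemma}
\begin{proof}
Let $H$ be the identity component of the stabilizer of $S=jZ$. After passing to $X/H$, it suffices to prove the following: if $S$ has finite stabilizer, then the sum map $\tilde Z^j\to S$ is generically finite, where $\tilde Z$ is a resolution of $Z$.

Suppose not. A general point of $\tilde Z^j$ lies on a smooth projective component $\Phi$ of the fiber over a smooth point $x\in S$, and one of the $j$ projections $p\colon\Phi\to X$ is not constant. At each point of $\Phi$, the differential of each factor $\tilde Z\to X$ has image in $T_xS$. So the invariant $1$-forms which vanish on $T_xS$ pull back to zero under $p$. They therefore vanish on the image $H_x\ne0$ of the Albanese variety of $\Phi$. Thus $\Lie H_x\subseteq T_xS$. There are only countably many abelian subvarieties, so one of them equals $H_x$ for a dense set of $x$. It is tangent to $S$ and hence stabilizes $S$, a contradiction.
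\end{proof}

\begin{lemma}\label{LemDescent}
Let $D$ be an ample $F$-divisor, $\Sigma\subseteq X(F)$ a finite set, and $x+H$ a translate of an abelian subvariety. There is an $F$-divisor $D'\preceq D$ with
\[
\delta(D')\le\Big(1-\frac{\dim H}{n}\Big)\delta(D),\qquad \nu_\Sigma(D')\ge\nu_{x+H+\Sigma}(D).
\]
If $H$ is defined over $F$, we may take $D'$ pulled back from $X/H$.
\end{lemma}
\begin{proof}
If $H=X$, take $D'=0$. Otherwise put $l=n-\dim H$ and $\nu=\nu_{x+H+\Sigma}(D)$. Let $H'$ be the orthogonal complement of $H$ for $D$. Let $\pi\colon X\to X/H$ be the projection and $\pi'=\pi|_{H'}$. Moving $x$ in $x+H$, we may assume that $x+H'$ is not contained in $D$. Let $D_1$ be the pullback of $D$ under $H'\to X$, $h'\mapsto x+h'$.

Over $\bar F$, choose the basis $z_i$ adapted to the filtration so that $z_1,\dots,z_l$ span $(\Lie X/H)^\vee$. At a point of $x+H+\Sigma$, expand a local equation of $D$ as a series in $z_1,\dots,z_l$ whose coefficients are functions of the other variables. The coefficients of the monomials of weight less than $\nu$ vanish along the whole coset of $H$, so they are zero. Hence $D_1$ has order at least $\nu$, for the weights of $X/H$, at every point of $H'\cap(H+\Sigma)$. It follows that $D_2=\pi^*\pi'_*D_1/\deg\pi'$ satisfies $\nu_\Sigma(D_2)\ge\nu$.

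Relative to the Hermitian form of $D$, the Hermitian form of $D_2$ is given by the orthogonal projector onto $\Lie H'$. Each Galois conjugate of $D_2$ is likewise given by an orthogonal projector of rank $l$, and it has the same $\nu_\Sigma$. Let $D'$ be the average of these conjugates. Its eigenvalues relative to $D$ lie in $[0,1]$ and have sum $l$. So $D'\preceq D$, and the product of the eigenvalues is at most $(l/n)^n$.
\end{proof}

The next lemma is a weighted form of the lower bound for the volume by successive minima; compare \cite{AI}.

\begin{lemma}\label{LemBezout}
Let $L$ be an ample divisor, $\Sigma$ a finite set, and $\mu_1,\dots,\mu_n>0$. Assume that for each irreducible $Z$ of dimension $d\ge1$ there is a divisor $D\preceq L$ with $\nu_\Sigma(D)\ge\nu_Z(D)+\mu_d$. Then
\[
\#\Sigma\cdot\mu_1\cdots\mu_n\le2^nn!\,\delta(L)^n .
\]
\end{lemma}
\begin{proof}
We first find a divisor $D'\preceq2L$ with $Z\not\subseteq D'$ and $\nu_\Sigma(D')\ge\mu_d$. After clearing denominators, let $D$ be the divisor of a section $\varphi$. Choose $x_0\in Z$ with $\nu_{x_0}(D)=\nu_Z(D)$, a monomial $z^\alpha$ of this weight occurring in $\varphi$ at $x_0$, and $c$ with $x_0+c\notin D$. By the theorem of the square,
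\[
\varphi(x+\exp z)\,\varphi(x+c-\exp z)
\]
is a power series in $z$ whose coefficients are sections of one line bundle, numerically equivalent to $2D$. The coefficient of $z^\alpha$ does not vanish at $x_0$. At any point $P$ it has order at least $\nu_P(D)-\nu_Z(D)$. Its divisor gives $D'$.

By homogeneity we may assume that the weights are integers. For a cycle $Z$, let $m_P(Z)$ be the ordinary multiplicity of its pullback under the finite flat map $z_i=\zeta_i^{w_i}$ in the formal coordinates at $P$. Then $m_P(X)=1$ and $m_P(P)=w_1\cdots w_n$. For a proper intersection we have $m_P(Z\cdot D')\ge m_P(Z)\nu_P(D')$.

Start from the cycle $X$, cut each component with its own divisor $D'$, and repeat. After $n$ steps we get an effective zero-cycle of degree at most $(2L)^n$ with $m_P\ge\mu_1\cdots\mu_n$ at each $P\in\Sigma$. The inequality follows.
\end{proof}

Let $T\subseteq X(F)$ be a finite subgroup and $\theta>0$. Call $D$ \emph{$\theta$-concentrated at $T$} if
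\[
\nu_{x+H+T}(D)\le\nu_T(D)-\theta\dim H
\]
for every translate $x+H$ of a non-zero abelian subvariety.

\begin{lemma}\label{LemConc}
Let $D$ be $\theta$-concentrated at $T$, and let $Z$ be irreducible of dimension $d\ge1$. Then some translate $D_1$ of $D$ satisfies $\nu_T(D_1)\ge\nu_Z(D_1)+\theta d^2/(6n)$.
\end{lemma}
\begin{proof}
Put $\mu=\theta d^2/(6n)$. If the claim fails, then $\nu_{x+Z}(D)>\nu_{x+T}(D)-\mu$ for all $x$. By induction, $\nu_{T+jZ}(D)>\nu_T(D)-j\mu$. Take $j=\lceil2n/d\rceil\le3n/d$. By Lemma~\ref{LemKneser}, $jZ$ contains a translate of some $H$ with $\dim H\ge d/2$. Since $j\mu\le\theta d/2$, this contradicts the hypothesis.
\end{proof}

\subsection{Vanishing on a subgroup}

\begin{prop}\label{PropZero}
Let $D$ be an $F$-divisor and $\varepsilon>0$. There are a non-zero abelian subvariety $H$ defined over $F$ and an $F$-divisor $D'\preceq D$, pulled back from $X/H$, such that
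\[
\nu_0(D)\le\nu_0(D')+33n\,\delta(D)+\varepsilon .
\]
\end{prop}
\begin{proof}
If an ample $D$ is $\theta$-concentrated at $0$, then Lemmas~\ref{LemBezout} and~\ref{LemConc} give $\theta\le12n\delta(D)/(n!)^{1/n}<33\delta(D)$. So for every ample $F$-divisor $D$ there is an $x+H$, with $H\ne0$, such that $\nu_{x+H}(D)>\nu_0(D)-33\delta(D)\dim H$.

Replace $D$ by the divisor of Lemma~\ref{LemDescent}. This does not decrease $\nu_0-33n\delta$, and it multiplies $\delta$ by at most $1-1/n$. After finitely many steps we reach an $F$-divisor $D_1\preceq D$ with $\nu_0(D_1)\ge\nu_0(D)-33n\delta(D)$, which either is not ample or has $\delta(D_1)<\varepsilon/(3n^2)$. In the first case take $D'=D_1$.

In the second case, the conclusion of Lemma~\ref{LemBezout} fails for $L=D_1$, $\Sigma=\{0\}$ and $\mu_d=\varepsilon/n$. So some irreducible $Z$ of positive dimension satisfies $\nu_{x+Z}(D_1)>\nu_x(D_1)-\varepsilon/n$ for all $x$. The Galois conjugates $Z'$ of $Z$ have the same property.

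Add such conjugates to one another for as long as the dimension can be increased. We get a sum $S$ of at most $n$ of them, so $\nu_S(D_1)\ge\nu_0(D_1)-\varepsilon$. It satisfies $\dim(S+Z')=\dim S$ for all $Z'$. Hence $S$ is stable under the abelian subvariety $H$ generated by all the $Z'-Z'$, which is non-zero and defined over $F$. Apply Lemma~\ref{LemDescent} to $D_1$ and a coset of $H$ in $S$.
\end{proof}

\begin{cor}\label{CorZero}
\begin{enumerate}
\item[(i)] If $X$ is $F$-simple and $T\subseteq X(F)$ is a finite subgroup, then every $F$-divisor satisfies $\nu_T(D)\le33n\,\delta(D)(\#T)^{-1/n}$.
\item[(ii)] Let $X_1,X_2$ be $F$-simple of dimension $g$, not $F$-isogenous, and equipped with weights and ample classes $L_1,L_2$. Let $T\subseteq(X_1\times X_2)(F)$ be a subgroup of order $N^{2g}$ which injects into both factors. Let $D$ be an $F$-divisor on $(X_1\times X_2)/T$ whose pullback has class $p_1^*L_1+p_2^*L_2$. Then, with $\delta_i=\delta(L_i)$,
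\[
\nu_0(D)\le66g\,\frac{\sqrt{\delta_1\delta_2}}{N}+33g\,\frac{\max\{\delta_1,\delta_2\}}{N^2}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
(i) Push $D$ forward to $X/T$ and divide by $\#T$. The result has $\nu_0\ge\nu_T(D)$ and $\delta=\delta(D)(\#T)^{-1/n}$. Apply Proposition~\ref{PropZero}, in which necessarily $D'=0$.

(ii) We have $\delta(D)=\sqrt{\delta_1\delta_2}/N$. The divisor $D'$ of Proposition~\ref{PropZero} is zero or comes from some $X_i/T$. In the latter case its pullback to $X_i$ is $\preceq L_i$, and (i) applies to it.
\end{proof}

\subsection{Vanishing on a ball in a subgroup}
Put $C_1=2\cdot10^{145}$.

\begin{thm}\label{ThmBall}
Let $X$ be $F$-simple and $T\subseteq X(F)$ a finite subgroup. Let $(\Sigma_\rho)_{0<\rho\le1}$ be subsets of $T$ containing $0$, with $\Sigma_\rho+\Sigma_{\rho'}\subseteq\Sigma_{\rho+\rho'}$ whenever $\rho+\rho'\le1$, and $\#\Sigma_\rho\ge(\rho/8)^n\#T$. Then every $F$-divisor satisfies
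\[
\nu_{\Sigma_1}(D)\le C_1n\,\delta(D)(\#T)^{-1/n}.
\]
\end{thm}
\begin{proof}
Write $\delta_T=\delta\cdot(\#T)^{-1/n}$. Non-zero $F$-divisors are ample. Let $M$ be the supremum of $\rho^{20}\nu_{\Sigma_\rho}(D)/(n\delta_T(D))$ over all $\rho$ and all non-zero $F$-divisors $D$. It is finite by Corollary~\ref{CorZero}(i) for the trivial group. We must show that $M\le C_1$, and we may assume $M>0$. Choose $(\rho,D)$ for which the ratio is at least $M/2$. Put
\[
\nu=\nu_{\Sigma_\rho}(D),\qquad \delta_0=\delta_T(D),\qquad \Sigma=\Sigma_{\rho/80}.
\]

\emph{Step 1: subvarieties of small codimension.} Let $Z$ be irreducible of dimension at least $19n/20$. We claim that some translate $D_1$ of $D$ has $\nu_\Sigma(D_1)\ge\nu_Z(D_1)+\nu/4$.

Otherwise $\nu_{S+Z}(D)\ge\nu_{S+\Sigma}(D)-\nu/4$ for every set $S$. Using this twice, with $\rho'=39\rho/40$, we get $\nu_{\Sigma_{\rho'}+2Z}(D)\ge\nu/2$. By Lemma~\ref{LemKneser}, $2Z$ contains a translate of an abelian subvariety of codimension at most $n/10$. Lemma~\ref{LemDescent} then gives an $F$-divisor $D'$ with $\nu_{\Sigma_{\rho'}}(D')\ge\nu/2$ and $\delta_T(D')\le\delta_0/10$. Since $(39/40)^{20}\ge1/2$, the ratio for $(\rho',D')$ is at least $5M/4$. This is impossible.

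\emph{Step 2: a concentrated divisor.} The number of monomials of weight less than $\ell$ is asymptotic to $\ell^n/(n!\,w_1\cdots w_n)$, and $(n!)^{1/n}>n/3$. Counting parameters on $X/T$ therefore gives an $F$-divisor $E$, numerically equivalent to $D$, with $\nu_T(E)\ge n\delta_0/3$.

As long as $E$ is not $\delta_T(E)/6$-concentrated at $T$, replace it by the divisor that Lemma~\ref{LemDescent} attaches to $T$ and an offending $x+H$. This does not decrease $\nu_T-n\delta_T/6$. So at each stage $\nu_T(E)\ge n\delta_0/6$, and hence $\delta_T(E)\ge\delta_0/198$ by Corollary~\ref{CorZero}(i). Each step multiplies $\delta_T$ by at most $1-1/n$, so the process stops. We obtain $E\preceq D$ which is $\delta_0/1188$-concentrated at $T$.

\emph{Step 3: conclusion.} Put $c=1/7128$ and $\lambda=\nu/(4cn\delta_0)$. Then $M\le8c\rho^{20}\lambda$, so we may assume $\lambda\ge1$. By Step 2 and Lemma~\ref{LemConc}, Lemma~\ref{LemBezout} applies to $L=D$ and $\Sigma\subseteq T$ with $\mu_d=c\delta_0d^2/n$. By Step 1, we may multiply $\mu_d$ by $\lambda$ when $d\ge19n/20$, hence for at least $n/20$ values of $d$. Thus
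\[
(\rho/640)^n\,\#T\cdot\lambda^{n/20}(c\delta_0)^n\frac{(n!)^2}{n^n}\le2^nn!\,\delta_0^n\,\#T .
\]
This gives $\rho\lambda^{1/20}\le1280e/c<2.5\cdot10^7$, and so $M\le8c(2.5\cdot10^7)^{20}<C_1$.
\end{proof}

\section{Theta functions and the slope inequality}\label{SecSlope}

Let $A=A_\Lambda$ be any polarized abelian variety of dimension $g$ over $K$, and let $\Sigma\subseteq A(K)_{\tor}$ be finite. Let $m$ be a positive integer with $m\psi(\Lambda,\Lambda)\subseteq2\Z$. Let $L_m$ be the pullback of the Poincar\'e bundle along the graph of the polarization $m\psi/2$. It has Riemann form $m\psi$ and trivial semicharacter, and $R:=h^0(A,L_m)=m^g\chi(\Lambda)$.

\subsection{The bundle of theta functions}
We use the coordinates of \S\ref{SubsecCoord} and the classical description of theta functions \cite[Ch.~3]{BL}. For $p=(\ba,\bb)\in V_\R$ put
\[
(U_p\vartheta)(z)=\exp\big(\pi im(\bb\tau\bb+2\bb z+\ba\bb)\big)\,\vartheta(z+\ba+\tau\bb).
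\]
The sections of $L_m$ on a fiber are the entire functions fixed by $U_\lambda$ for all $\lambda\in\Lambda$. The norm of $\vartheta$ at the image of $p$ is $|(U_p\vartheta)(0)|$. Let $\Lambda_2\subseteq\frac1m\Z^g$ be the lattice of $\bb$-components of $\Lambda$. A basis of sections is given by
\begin{equation}\label{EqTheta}
\vartheta_\mu=\sum_{\bb\in\mu+\Lambda_2}c_{\bb}\exp\big(\pi im(\bb\tau\bb+2\bb z)\big),\qquad \mu\in\tfrac1m\Z^g/\Lambda_2,
\end{equation}
where the $c_{\bb}$ have absolute value $1$ and do not depend on $\tau$. Up to such constants, $U_p$ shifts the index $\bb$ by the $\bb$-component of $p$. By \eqref{EqTau}, the term of index $\bb$ is $t^{mQ(\bb)/2}$ times a holomorphic unit, and $\mathrm{Im}\,\tau$ is bounded below near $s=0$.

Choose a Galois cover $B'\to B$, of degree $d$, with sufficiently divisible ramification indices at the bad places. It may depend on $m$ and $\Sigma$. Then the $\vartheta_\mu$, and the $U_p\vartheta_\mu$ for lifts $p$ of points of $\Sigma$, are holomorphic in $(s,z)$ near every point of $B'$. Extend the direct image of $L_m$ to a vector bundle $\cF$ on $B'$ by declaring the $\vartheta_\mu$ to be local frames.

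For the Haar probability measure on a fiber, the $\vartheta_\mu$ are orthogonal, and their squared norm is a constant times $(\det\mathrm{Im}\,\tau)^{-1/2}$. Let $\omega'$ be the Hodge bundle on $B'$. The frame $dz_1\wedge\dots\wedge dz_g$ of $\det\omega'$ has squared norm a constant times $\det\mathrm{Im}\,\tau$. So $(\det\cF)^{2}\otimes(\det\omega')^{R}$ has local frames of constant norm everywhere, and it has degree $0$. Hence
\begin{equation}\label{EqDegF}
\deg\cF=-\tfrac12R\deg\omega'\ge-\tfrac12Rd\deg\omega_A .
\end{equation}

\subsection{The slope inequality}
Fix a good place $v_0$ and put $\Omega=\omega_A(v_0)$. Local frames of $\Omega$ give coordinates on $\Lie A$. These are the N\'eron coordinates at $v\ne v_0$, and $z/t$ at $v_0$. As weights on $A$ we take the slopes of the Harder--Narasimhan filtration of $\Omega$. They do not depend on $v_0$. Since $\omega_A$ is nef and $\deg\Omega=\fh$,
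\begin{equation}\label{EqWeights}
w_i\ge1,\qquad (w_1\cdots w_g)^{1/g}\le\fh/g .
\end{equation}

Let $\vartheta$ be a local section of $\cF$ at a point above $v$. Expand the $U_p\vartheta$, for lifts $p$ of the points of $\Sigma$, in Taylor series in the coordinates given by $\Omega$. The \emph{order of $\vartheta$ along $\Sigma$} is the least $t$-adic order of a coefficient. It is non-negative. We say that $v$ has \emph{gain} $\sigma_v\ge0$ if, at every point above $v$, the members of some local frame of $\cF$ have average order at least $m\sigma_v$ along $\Sigma$.

\begin{prop}\label{PropSlope}
Assume that the divisor $D$ of every non-zero element of $H^0(A,L_m)$ satisfies $\nu_\Sigma(D)\le m\ell$. If each $v$ has gain $\sigma_v$, then
\[
\sum_v\sigma_v\le\ell+\frac{\deg\omega_A}{2m}.
\]
\end{prop}
\begin{proof}
For $P\in\Sigma$, truncate the Taylor series of $U_p\vartheta$ by discarding the monomials of weight greater than $m\ell$. A change of the local choices multiplies $U_p\vartheta$ by a constant of absolute value $1$ and by the exponential of a quadratic form in $z$. So the truncations glue to a morphism from $\cF$ to a vector bundle $\mathcal J_P$ on $B'$.

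Filter $\mathcal J_P$ by degree and then by the Harder--Narasimhan filtration of $\Omega$. Up to a twist by a line bundle of degree $0$, the graded pieces are pullbacks of tensor products of symmetric powers of the graded pieces of $\Omega$. In characteristic $0$ they are semi-stable, and their slopes are at most $dm\ell$.

By hypothesis $\cF\to\bigoplus_P\mathcal J_P$ is injective. The saturation of its image has degree at most $Rdm\ell$. By the definition of the gains, this degree is at least $\deg\cF+Rdm\sum_v\sigma_v$. Now use \eqref{EqDegF}.
\end{proof}

\section{Local estimates}\label{SecLocal}

Let $\mathsf v_r\le(2\pi e/r)^{r/2}$ be the volume of the unit ball in $\R^r$. We use the convention $0^0=1$.

\subsection{Counting leading terms}
The following lemma exploits a subgroup of the special fiber. For potentially good reduction, this idea appears in \cite{LY} and \cite[\S10]{GG}.

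\begin{lemma}\label{LemCount}
Fix $v$ and put $r=r_v$. Let $\Lambda_0$ be a group with $\Lambda\cap Y\subseteq\Lambda_0\subseteq\Lambda\cap V^\gamma$. Let $(x,y)\in\C^{r+a}\times\C^u$ be linear coordinates on $\C^g$, holomorphic in $s$, and let $\beta_1,\dots,\beta_u\in\Q_{>0}$. Assume that:
\begin{enumerate}
\item[(a)] $\xi_1,\dots,\xi_r$ are the first $r$ coordinate vectors;
\item[(b)] $y_j(\lambda)$ is divisible by $t^{\beta_j}$ for all $\lambda\in\Lambda_0$;
\item[(c)] at $s=0$, the group $\Lambda_0/(\Lambda\cap Y)$ embeds as a lattice in $\C^{r+a}/\C^r$, polarized by $\psi$ with Pfaffian $\chi_0$.
\end{enumerate}
Let $\sigma>0$. Then $\cF$ has a local frame such that $\vartheta(s,x,t^\beta\eta)$ has $t$-adic order greater than $m\sigma$ for all its members $\vartheta$, with at most
\begin{equation}\label{EqCount}
(1+o(1))\,m^g\chi_0\cdot\frac{\sigma^u}{u!\,\beta_1\cdots\beta_u}\cdot\frac{\mathsf v_r(2\sigma)^{r/2}}{\kappa_v(\Lambda^\vee)}\qquad(m\to\infty)
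\end{equation}
exceptions.
\end{lemma}
\begin{proof}
Let $\vartheta$ be a local section of $\cF$ for which this order is at most $m\sigma$. Let $G(x,\eta)$ be the leading coefficient in $s$ of $\vartheta(s,x,t^\beta\eta)$. It has three properties.

First, $G$ is a polynomial in $\eta$ whose monomials $\eta^\alpha$ satisfy $\sum\alpha_j\beta_j\le m\sigma$.

Second, $G$ is periodic in $x_1,\dots,x_r$. Its Fourier modes are indexed by the $\bar\bb\in\frac1m\overline{\Lambda^\vee}$. By \eqref{EqQ} and \eqref{EqTheta}, the mode $\bar\bb$ of $\vartheta$ has order at least $m|\bar\bb|^2/2$. So only modes with $|\bar\bb|^2\le2\sigma$ occur in $G$.

Third, let $\lambda=(\ba,\bb)\in\Lambda_0$. Then $\tau\bb=\tau_0(s)\bb$ is holomorphic. Taking leading coefficients in $U_\lambda\vartheta=\vartheta$ and using (b), we get
\[
G(x,\eta)=j_\lambda(x)\,G(x+x_\lambda,\eta+\eta_\lambda).
\]
Here $(x_\lambda,\eta_\lambda)$ is the value of $\lambda$ at $s=0$, and $j_\lambda$ is the exponential factor of $U_\lambda$ at $s=0$, $y=0$. It does not depend on $x_1,\dots,x_r$, because $\lambda\in Y^\perp$.

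Let $\mathcal G$ be the space of entire functions with these three properties. Order the monomials in $\eta$ by degree and then lexicographically. For $G\in\mathcal G$, the coefficient $G_0$ of the largest monomial satisfies $G_0(x)=j_\lambda(x)G_0(x+x_\lambda)$. By (c), the solutions of this equation in a given Fourier mode are the sections of a line bundle with Riemann form $m\psi$ on a complex torus of dimension $a$. They form a space of dimension $m^a\chi_0$. Counting monomials and modes shows that $\dim\mathcal G$ is at most \eqref{EqCount}.

Now take any frame, and consider its members $\vartheta_i$ of order $o_i\le m\sigma$. Suppose their leading coefficients satisfy a relation $\sum c_iG_i=0$. Choose $i_0$ with $c_{i_0}\ne0$ and $o_{i_0}$ maximal, and replace $\vartheta_{i_0}$ by $\sum c_it^{o_{i_0}-o_i}\vartheta_i$. We still have a frame, and one order has increased. The orders lie in a discrete set, so after finitely many steps there is no such relation. Then at most $\dim\mathcal G$ members have order at most $m\sigma$.
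\end{proof}

\subsection{Bad places}

\begin{prop}\label{PropBad}
Let $\Sigma=\{0\}$. For large $m$, each bad place $v$ has gain $f_v\Delta_v(\Lambda)^{2/f_v}/600$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{LemCount} to $\Lambda_0=\Lambda\cap V^\gamma$ and the coordinates of \S\ref{SubsecCoord}, so that $\chi_0=\chi_v(\Lambda)$. We have $u!\ge(u/e)^u$ and $r^r(2u)^{2u}\ge(f_v/2)^{f_v}$. By \eqref{EqCovol}, the proportion of exceptions is at most
\[
(1+o(1))\,(8\pi e\sigma/f_v)^{f_v/2}\,\Delta_v(\Lambda)^{-1}.
\]
For $\sigma=f_v\Delta_v(\Lambda)^{2/f_v}/300$ and large $m$, this is less than $1/2$. So $v$ has gain $\sigma/2$.
\end{proof}

\subsection{The diagonal at a good place}
Let $T=\Lambda'/\Lambda\subseteq A(K)$ be a finite subgroup. View the fiber $A_{v_0}$ as a constant abelian variety over $K$, and embed $T$ in $A\times A_{v_0}$ by $P\mapsto(P,P(v_0))$. Put $X_{v_0}=(A\times A_{v_0})/T$, polarized by $\psi\oplus\psi$. We apply \S\ref{SecSlope} to $X_{v_0}$, with $\Sigma=\{0\}$ and the same place $v_0$.

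\begin{prop}\label{PropDiagonal}
For $m$ larger than a bound independent of $v_0$, the place $v_0$ has gain $g\chi(\Lambda)^{1/g}/24$ for $X_{v_0}$.
\end{prop}
\begin{proof}
Near $v_0$, the lattice of $X_{v_0}$ is $\{(\lambda_1,\lambda_2)\in\Lambda'\times\Lambda':\lambda_1-\lambda_2\in\Lambda\}$. Its covolume is $\chi(\Lambda)^2/\#T$. Let $\Lambda_0$ be the diagonal copy of $\Lambda'$. At $t=0$ it is the lattice of an abelian subvariety of dimension $g$, and $\chi_0=2^g\chi(\Lambda)/\#T$. Let $y_1,\dots,y_g$ be constant linear forms in $z$ which cut out the Lie algebra of this subvariety.

The periods are holomorphic in $t$, so Lemma~\ref{LemCount} applies with $r=0$, $a=u=g$ and $\beta_j=1$. The proportion of exceptions is at most $(1+o(1))(2\sigma)^g/(g!\,\chi(\Lambda))$, and the count does not depend on $v_0$. For $\sigma=g\chi(\Lambda)^{1/g}/12$ and large $m$, this is less than $1/2$. Passing from the coordinates $(x,y/t)$ to $(x/t,y/t)$ can only increase the orders. So $v_0$ has gain $\sigma/2$.
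\end{proof}

\subsection{Balls in the skeleton}

\begin{prop}\label{PropSkeleton}
Let $T\subseteq A(K)$ be a finite subgroup and let $r=r_v\ge1$. There are subsets $\Sigma_\rho\subseteq T$ satisfying the conditions of Theorem~\ref{ThmBall} such that, for $\Sigma=\Sigma_1$ and large $m$, the place $v$ has gain $r\kappa_v(\Lambda)^{2/r}/1700$.
\end{prop}
\begin{proof}
The flat torus $\mathbb S=(V/Y^\perp)_\R/\bar\Lambda$ has volume $\kappa_v(\Lambda)$ and receives a homomorphism from $T$. Let $R_0$ be the radius of the metric ball around $0$ which has half of the volume. Then $\mathsf v_rR_0^r\ge\kappa_v(\Lambda)/2$, so
\[
R_0^2\ge r\kappa_v(\Lambda)^{2/r}/69 .
\]
Let $\Sigma_\rho$ be the set of points of $T$ whose image lies within distance $\rho R_0/2$ of $0$. These sets contain $0$ and satisfy the condition on sums.

A metric ball in $\mathbb S$ is represented by the intersection of a Euclidean ball with the Voronoi cell, which is convex. Hence a ball of radius $\rho R_0/4$ occupies at least a proportion $(\rho/4)^r/2\ge(\rho/8)^g$ of $\mathbb S$. By averaging over its center, some such ball contains the images of at least $(\rho/8)^g\#T$ points of $T$. Subtracting one of these points from the others gives $\#\Sigma_\rho\ge(\rho/8)^g\#T$.

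The images in $\mathbb S$ of the indices $\mu$ in \eqref{EqTheta} equidistribute as $m\to\infty$. So for large $m$, at least a third of them are at distance greater than $R_0$ from $0$. For such a $\mu$ and a lift $p$ of a point of $\Sigma_1$, every index $\bb$ in $U_p\vartheta_\mu$ has $|\bar\bb|\ge R_0/2$. By \eqref{EqQ}, $\vartheta_\mu$ has order at least $mR_0^2/8$ along $\Sigma_1$. So $v$ has gain $R_0^2/24$.
\end{proof}

\section{Three bounds for simple abelian varieties}\label{SecThree}

\begin{prop}\label{PropThree}
Let $A=A_\Lambda$ be traceless and $K$-simple of dimension $g$. Let $T=\Lambda'/\Lambda\subseteq A(K)$ be a finite subgroup, and put $N=(\#T)^{1/2g}$. Then:
\begin{enumerate}
\item[(i)] $fN\le125000\,\fh$;
\item[(ii)] $N^2\le1600^2\,\fh/g$;
\item[(iii)] $r_v\big(\kappa_v(\Lambda)\kappa_v(\Lambda'^\vee)\big)^{1/r_v}N\le1700\,C_1\fh$ for every place with $r_v\ge1$.
\end{enumerate}
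\end{prop}
\begin{proof}
By \eqref{EqWeights}, the divisor $D$ of a section of $L_m$ on $A_\Lambda$ satisfies $g\,\delta(D)\le m\fh\chi(\Lambda)^{1/g}$. The same holds for every stable lattice.

(i) Combine Proposition~\ref{PropSlope}, Corollary~\ref{CorZero}(i) for the trivial group, and Proposition~\ref{PropBad}. Letting $m\to\infty$, we get for every stable lattice $\Lambda_1$
\[
\sum_{v\text{ bad}}f_v\Delta_v(\Lambda_1)^{2/f_v}\le19800\,\fh\,\chi(\Lambda_1)^{1/g}.
\]
Apply this to $\Lambda'$ and to $\Lambda^\vee$. By Lemma~\ref{LemDual}, the Cauchy--Schwarz inequality and \eqref{EqChi},
\[
\frac f{2\pi}\le\sum_{v\text{ bad}}f_v\big(\Delta_v(\Lambda')\Delta_v(\Lambda^\vee)\big)^{1/f_v}\le\frac{19800\,\fh}{N}.
\]

(ii) Let $F=\C(B\times B)$, and let $X_1,X_2$ be the pullbacks of $A$ under the two projections. They are $F$-simple, because $F$ is a regular extension of $K$ in both ways. They are not $F$-isogenous, because the first factor of $\pi_1(U\times U)$ acts trivially on the homology of $X_2$ but not on that of $X_1$.

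Give $X_1$ the weights of $A$, and give $X_2$ weights equal to $1$. Put $b=\sqrt{\fh/g}/N$. By Corollary~\ref{CorZero}(ii) and \eqref{EqWeights}, a non-zero section of $L_m$ on $(X_1\times X_2)/T$ has $\nu_0\le m\ell$, where
\[
\ell=g\chi(\Lambda)^{1/g}(66b+33b^2).
\]
In other words, the map from sections to jets of weight at most $m\ell$ is a generically injective map of vector bundles on $U\times U$. For each $m$, it remains so on $U\times\{v_0\}$ for a general $v_0$.

The restricted family is $X_{v_0}$. Since $\omega_{X_{v_0}}=\omega_A\oplus\mathcal O_B^{\,g}$, our weights are those of \S\ref{SecSlope}. Propositions~\ref{PropSlope} and~\ref{PropDiagonal} give $g\chi(\Lambda)^{1/g}/24\le\ell+\deg\omega_A/(2m)$. Letting $m\to\infty$, we find $1/24\le66b+33b^2$. Hence $b\ge1/1600$.

(iii) Proposition~\ref{PropSlope}, Theorem~\ref{ThmBall} and Proposition~\ref{PropSkeleton} give, as $m\to\infty$,
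\[
r_v\kappa_v(\Lambda)^{2/r_v}\le1700\,C_1\fh\,\chi(\Lambda)^{1/g}N^{-2}.
\]
The same inequality holds for $\Lambda'^\vee$, using the group $\Lambda^\vee/\Lambda'^\vee$. Take the geometric mean of the two and use \eqref{EqChi}.
\end{proof}

\section{Proofs of the main results}\label{SecProofs}

\subsection{Reduction}\label{SubsecReduction}
For an abelian subvariety $A'\subseteq A$ defined over $K$, we have $\#A(K)_{\tor}\le\#A'(K)_{\tor}\cdot\#(A/A')(K)_{\tor}$. The hypotheses of both theorems pass to $A'$ and $A/A'$, and both upper bounds are multiplicative in the dimension. So we may assume that $A$ is traceless and $K$-simple. It suffices to bound $N=(\#T)^{1/2g}$ for every finite subgroup $T=\Lambda'/\Lambda$ of $A(K)$.

If $N<125000$, then $N^2<10^{11}$ and both bounds hold. So assume $N\ge125000$. Proposition~\ref{PropThree}(i) gives $f\le\fh$, and Lemma~\ref{LemArakelov} then gives
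\begin{equation}\label{EqHq}
\fh\le2gq .
\end{equation}

\subsection{Proof of Theorem~\ref{ThmGeneral}}
By Proposition~\ref{PropThree}(ii) and \eqref{EqHq}, we have $N^2\le2\cdot1600^2q\le10^{11}(q+1)$. \qed

\subsection{Proof of Theorem~\ref{ThmOptimal}}
Let $v$ be a place with $a_v=0$. Then $\chi_v=1$ for all lattices. By \eqref{EqCovol}, \eqref{EqChi} and Lemma~\ref{LemDual},
\[
\kappa_v(\Lambda)\kappa_v(\Lambda'^\vee)=\frac{c_v(\Lambda^\vee)c_v(\Lambda')}{\chi(\Lambda^\vee)\chi(\Lambda')}\ge4^{-u_v}\#T\ge(N/2)^{2g}.
\]
The right side exceeds $1$, so $r_v\ge1$. For $x\ge e$ and $1\le r\le g$ we have $rx^{g/r}\ge gx$. Apply this with $x=(N/2)^2$. Proposition~\ref{PropThree}(iii) and \eqref{EqHq} then give
\[
gN^3/4\le1700\,C_1\fh\le3400\,C_1gq .
\]
So $N^3\le10^{150}q$, which proves the upper bound.

For the lower bound, let $n\ge3$ be the least integer with $n^3\ge q+1$. The genus of $X(n)$ is $0$ if $n\le5$, and otherwise it is at most $n^3/24\le(n-1)^3\le q$. The $g$-th power of the universal elliptic curve is totally degenerate at the cusps. It has $n^{2g}\ge(q+1)^{2g/3}$ rational points of order dividing $n$. \qed

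\subsection{Proof of Corollary~\ref{CorIntro}}
(i) At a bad place $v$, the totally real field acts up to isogeny on the abelian part of the fiber, which has dimension $a_v<g$. The degree of a totally real field acting on a complex abelian variety divides its dimension. So $a_v=0$, and Theorem~\ref{ThmOptimal} applies.

(ii) Replace $A$ by a $K$-simple abelian subvariety with a bad place $v$. It is traceless. Take $T=A[n]$, so that $N=n$, $\Lambda=n\Lambda'$ and $\Lambda'^\vee=n\Lambda^\vee$. We may assume $n\ge125000$, so \eqref{EqHq} holds. The local monodromy is quasi-unipotent and trivial modulo $n$, hence unipotent. Thus $u_v=0$, $r_v\ge1$ and $c_v=\kappa_v$. By Lemma~\ref{LemDual},
\[
\kappa_v(\Lambda)\kappa_v(\Lambda'^\vee)=n^{2r_v}c_v(\Lambda')c_v(\Lambda^\vee)\ge n^{2r_v}.
\]
Proposition~\ref{PropThree}(iii) now gives $n^3\le3400\,C_1gq\le10^{150}gq$. \qed

\end{document}
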